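\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\cst}{\textit{C}*}
\newcommand{\emb}{\trianglelefteq}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\spec}{sp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
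\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title{Filling families and local pure infiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Kirchberg and Sierakowski, a \cst-algebra is strongly
purely infinite if it has a filling family with the matrix
diagonalization property. We show that the filling family need only
consist of properly infinite elements, provided that some family which
merely separates ideals has the diagonalization property. For Hausdorff
primitive spectrum it is enough to test one full element. We then show
that diagonalization cannot be omitted: there is a unital separable
nuclear continuous field of Kirchberg algebras over the Hilbert cube
whose unit is not properly infinite. Thus local pure infiniteness, in
the sense of Blanchard and Kirchberg, does not imply weak pure
infiniteness, even for nuclear algebras. Finally we prove the Global
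Glimm property for locally purely infinite algebras that do not have
$C^*(F_2)$ as a subquotient, and show that it fails for a nowhere
scattered nuclear algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A separable nuclear \cst-algebra absorbs $\cO_\infty$, and so comes
within reach of Kirchberg's classification, exactly when it is strongly
purely infinite. This property involves several elements at once. One
would like to deduce it from a condition on single elements, and there
are three candidates. A \cst-algebra is
\begin{itemize}
\item \emph{purely infinite} if every positive element $a$ is properly
infinite, that is, $a\oplus a\precsim a$ \cite{KR1};
\item \emph{weakly purely infinite} if, for one fixed $n$, the element
$a^{\oplus n}$ is properly infinite for every positive $a$ \cite{KR2};
\item \emph{locally purely infinite} if it has a filling family
(Def.~\ref{def:basic}) of properly infinite elements. This is equivalent
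to the original definition in \cite{BK}, see Remark~\ref{rem:BK}.
\end{itemize}
Strong pure infiniteness implies the first property, and each property
implies the next.

Blanchard and Kirchberg \cite{BK} proved that all four notions agree
when the primitive spectrum is Hausdorff and of finite dimension. They
left the general case open. Kirchberg and Sierakowski
\cite[thm.~1.1]{KS} proved, for arbitrary spectrum, that an algebra is
strongly purely infinite if it has a filling family in which every
finite tuple has the matrix diagonalization property. A recent preprint
of OpenAI \cite[thms.~1.1, 1.2]{OAI} shows that pure infiniteness always
implies strong pure infiniteness, and that weak pure infiniteness does
so for exact algebras. After these results the natural question is
whether the theorem of \cite{KS} needs diagonalization at all, that is,
whether locally purely infinite algebras, or at least the nuclear ones,
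are strongly purely infinite. We weaken the diagonalization hypothesis,
and we prove that it cannot be removed.

In Section \ref{sec:criterion}, after the preliminaries in
Section \ref{sec:prelim}, we let different families carry the two
hypotheses of \cite{KS}. We say that a family \emph{separates ideals} if
each closed ideal is generated by the members that it contains, and we
write $\supp g$ for the set of primitive ideals that do not contain $g$.

\begin{thm}\label{thm:criterion}
For a locally purely infinite \cst-algebra $A$ the following are
equivalent.
\begin{itemize}
\item[(i)] $A$ is strongly purely infinite.
\item[(ii)] Some family $\cG\subseteq(A\ot\cK)_+$ separates ideals and
has the diagonalization property.
\item[(iii)] Whenever $K_j\subseteq V_j\subseteq\Prim A$ with $K_j$
compact and $V_j$ open $(j=1,2)$, there is a pair $(g_1,g_2)$ of
properly infinite elements of $(A\ot\cK)_+$ that has the diagonalization
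property and satisfies $K_j\subseteq\supp g_j\subseteq V_j$.
\end{itemize}
If $\Prim A$ is Hausdorff, they are also equivalent to:
\begin{itemize}
\item[(iv)] $A\ot\cK$ is generated as an ideal by positive elements $g$
such that the pair $(g,g)$ has the diagonalization property.
\end{itemize}
\end{thm}

A family as in \cite[thm.~1.1]{KS} consists of properly infinite
elements and separates ideals. So Theorem \ref{thm:criterion} contains
that theorem, which we use in the last step of the proof.

In Sections \ref{sec:euler} and \ref{sec:field} we prove our main
result, which answers the question above in the negative.

\begin{thm}\label{thm:example}
There is a unital separable nuclear \cst-algebra $A$ such that
\begin{itemize}
\item[(i)] $A$ is a continuous field over the Hilbert cube, and every
fibre is simple and purely infinite;
\item[(ii)] the unit of $A$ is not properly infinite.
\end{itemize}
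The algebra $A$ is locally purely infinite but not weakly purely
infinite. In particular, it does not absorb $\cO_\infty$.
\end{thm}

Hence the dimension hypothesis in \cite{BK} is necessary, and ``weakly''
cannot be replaced by ``locally'' in \cite[thm.~1.2]{OAI}. By
\cite{HRW}, absorption of $\cO_\infty$ passes from the fibres to a
separable field over a finite-dimensional base; we see that this fails
over the Hilbert cube. The example also shows that condition (iv) of
Theorem \ref{thm:criterion} is not sufficient for non-Hausdorff
spectrum (Remark \ref{rem:nonHausdorff}).

The closest earlier result is the recent construction in \cite{K1} of a
properly infinite algebra that is not $K_1$-injective. By \cite{BRR} it
amounts to a unital $C(X)$-algebra that is not properly infinite although
its fibres are. Section \ref{sec:euler} produces an algebra of this kind
as an intermediate step, and we claim no novelty for that existence
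statement. Our obstruction is of Euler class type, in the tradition of
\cite{DD,Ror}. The task of Section \ref{sec:field} is to make the fibres
simple and purely infinite without losing the obstruction.

In Section \ref{sec:glimm} we turn to weak pure infiniteness. An algebra
has the \emph{Global Glimm property} if, for each positive $a$ and each
compact $K\subseteq\supp a$, there is $x\in\her(a)$ with $x^2=0$ and
$K\subseteq\supp x$, cf.\ \cite[thm.~3.6]{TV}.

\begin{thm}\label{thm:glimm}
Suppose that the full group algebra $C^*(F_2)$ is not a quotient of a
\cst-subalgebra of $A$. If $A$ is locally purely infinite, then it has
the Global Glimm property. If $A$ is weakly purely infinite, then it is
strongly purely infinite.
\end{thm}

The hypothesis holds for all locally reflexive algebras, in particular
for exact ones \cite[chp.~9]{BO}. The main device in the proof is taken
from \cite{OAI}. What we add is that it works without a fixed
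amplification and that exactness enters only through $C^*(F_2)$. We do
not decide whether weak pure infiniteness implies pure infiniteness for
\emph{all} \cst-algebras. This would have followed from a positive
solution of the Global Glimm Problem \cite[prob.~LXXIII]{STW}, but we end
the paper with a counterexample to that problem.

\section{Notation and preliminary results}\label{sec:prelim}

We write $\cK$ for the compact operators on $\ell_2$, $\precsim$ for
Cuntz comparison, $\her(a):=\overline{aAa}$ and
$A_\infty:=\ell_\infty(A)/c_0(A)$. The ideal that corresponds to an open
set $V\subseteq\Prim A$ is $A(V)$. Compact sets need not be Hausdorff.
``Unital completely positive'' is abbreviated to u.c.p. For positive
matrices $a,b$ over $A$ we write $b\emb a$ if $b=z^*z$ for some $z$ with
$zz^*\in\her(a)$, and we then call $zz^*$ a \emph{copy} of $b$. The
relation $\emb$ is transitive and respects direct sums.

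\begin{rems}\label{rems:basic}
The following facts are standard, see \cite{KR1,KR2}.

(i) The sets $K_\eps(a):=\{\fp\in\Prim A\,;\ \|a+\fp\|\ge\eps\}$ are
compact. For $a\ge0$, every compact subset of $\supp a$ lies in
$\supp(a-\eps)_+$ for some $\eps>0$. For compact $K$ the condition
$K\subseteq\supp x$ is therefore open in $x$.

(ii) If $a,b\ge0$ and $\|a-b\|<\eps$, then $(b-\eps)_+=d^*ad$ for a
contraction $d$. If $b\precsim a$ and $\eps>0$, then
$(b-\eps)_+\emb(a-\delta)_+$ for some $\delta>0$.

(iii) If $a$ is properly infinite and $\supp b\subseteq\supp a$, then
$b\precsim a$. Finite direct sums of properly infinite elements are
properly infinite. The algebras $C_0(Y,\cO_2)$ are purely infinite.
\end{rems}

\begin{definition}[\cite{KR2,KS}]\label{def:basic}
A set $\cF\subseteq A_+$ is a \emph{filling family} if, for every
hereditary \cst-subalgebra $D$ and every primitive ideal
$\fp\not\supseteq D$, there is $z\in A$ with $z^*z\in D$ and
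$zz^*\in\cF\setminus\fp$.

A tuple $(a_1,\dots,a_n)$ in $A_+$ has the \emph{diagonalization
property} if, for every $[a_{ij}]\in M_n(A)_+$ with $a_{jj}=a_j$ and
every $\eps>0$, there are $s_j\in A$ with
\[
\|s_j^*a_js_j-a_j\|<\eps\quad\text{and}\quad
\|s_i^*a_{ij}s_j\|<\eps\ \ (i\ne j).
\]
A family has this property if all finite tuples of its members, with
repetitions allowed, have it. The algebra $A$ is \emph{strongly purely
infinite} if all pairs in $A_+$ have it. In that case so does the family
$A_+$ \cite[lem.~5.7]{KR2}.
\end{definition}

If $(g,g)$ has the diagonalization property, then $g$ is properly
infinite: use the matrix whose four entries equal $g$.

Let $X$ be a compact metrizable space. A unital $C(X)$-algebra $A$ has
fibres $A_x:=A/C_0(X\setminus\{x\})A$, and
\begin{equation}\label{eq:fibre}
\|a_x\|=\inf\{\|\chi a\|\,;\ \chi\in C(X),\ 0\le\chi\le1,\ \chi(x)=1\}.
\end{equation}
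So $x\mapsto\|a_x\|$ is upper semicontinuous. We call $A$ a
\emph{continuous field} if these functions are continuous. By
\eqref{eq:fibre}, $C(X)$-linear contractions and isometries induce
contractions and isometries on the fibres. We need two deep theorems.

\begin{thm}[Blanchard {\cite[thm.~3.2]{Bla}}]\label{thm:Bla}
A unital separable continuous field over $X$ with non-zero nuclear
fibres has a unital $C(X)$-linear embedding into $C(X,\cO_2)$.
\end{thm}

\begin{thm}[Kirchberg; see {\cite[thm.~3.23]{Gabe}}]\label{thm:Gabe}
Let $R$ be unital, separable and nuclear, and let
$\varphi,\psi\colon R\to B$ be unital *-homomorphisms, each of which
commutes with some unital copy of $\cO_2$ in $B$. If $\varphi(a)$ and
$\psi(a)$ generate the same closed ideal of $B$ for every $a\in R_+$,
then $\varphi$ and $\psi$ are approximately unitarily equivalent.
\end{thm}

\section{Filling families of properly infinite elements}
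\label{sec:criterion}

In this section $A$ is locally purely infinite. Explicitly, if a
hereditary \cst-subalgebra is not contained in $\fp\in\Prim A$, then it
has a properly infinite element outside $\fp$.

Definition \ref{def:basic} gives no bound for the $s_j$. To move the
diagonalization property from one family to another we therefore need
copies of whole elements, and not only of their cut-downs.

\begin{lem}\label{lem:copies}
Let $a\in A_+$ be properly infinite, $\eps>0$ and $c:=(a-\eps)_+$. There
are $\delta>0$ and $v_1,v_2,\ldots\in A$ with $v_k^*v_k=c$,
$v_k^*v_l=0$ for $k\neq l$, and $v_kv_k^*\in\her((a-\delta)_+)$.
\end{lem}

\begin{proof}
Fix $0<\delta_1<\delta_2<\dots<\eps$ and put $a_k:=(a-\delta_k)_+$.
Given $k$, choose $\eta\in(\delta_k,\delta_{k+1})$. Cover $K_\eta(a)$ by
the supports of finitely many, say $m_k$, properly infinite elements of
$\her(a_k)$. Their direct sum is properly infinite, so
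$(a-\eta)_+^{\oplus n}\precsim a_k^{\oplus m_k}$ for every $n$. We cut
down and use $c\in\her(a_{k+1})$ to get
\[
c\oplus a_{k+1}^{\oplus m_{k+1}}\emb a_k^{\oplus m_k}\qquad(k\ge1).
\]
Since $a^{\oplus m_1}\precsim a$, there is $\delta>0$ with
$a_1^{\oplus m_1}\emb(a-\delta)_+$. So $\her((a-\delta)_+)$ contains a
copy of $c$ and, orthogonal to it, a copy of $a_2^{\oplus m_2}$. The
hereditary subalgebra of the latter contains orthogonal copies of $c$
and $a_3^{\oplus m_3}$, and so on.
\end{proof}

\begin{rem}\label{rem:BK}
The elements $v_kv_l^*$ generate a copy of $C^*(c)\ot\cK$. Hence a
hereditary subalgebra that is not contained in $\fp$ has a stable
subalgebra that is not contained in $\fp$. This is the definition of
local pure infiniteness in \cite{BK}. The converse holds because
strictly positive elements of stable algebras are properly infinite
\cite{KR1}.
\end{rem}

\begin{definition}
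Let $V\subseteq\Prim A$ be open. A hereditary \cst-subalgebra $C$ of $A$
is \emph{$V$-large} if every $b\in A(V)_+$ equals $z^*z$ for some
$z\in A$ with $zz^*\in C$. It is \emph{large near} a compact set $K$ if
it is $V$-large for some open $V\supseteq K$.
\end{definition}

\begin{lem}\label{lem:large}
If $a\in A_+$ is properly infinite and $K\subseteq\supp a$ is compact,
then $\her((a-\delta)_+)$ is large near $K$ for all small $\delta>0$.
\end{lem}

\begin{proof}
Choose $c=(a-\eps)_+$ with $K\subseteq V:=\supp c$, and take $v_k$ from
Lemma \ref{lem:copies}. Let $b\in A(V)_+$ and $\eta>0$. By
Remark \ref{rems:basic}(ii), $(b-\eta)_+$ is a finite sum of elements
$r^*cr$. The remainder $b-(b-\eta)_+$ lies in $A(V)_+$ and has norm at
most $\eta$. Iteration gives a norm convergent series
$b=\sum_kr_k^*cr_k$. Put $z:=\sum_kv_kr_k$.
\end{proof}

\begin{lem}\label{lem:separate}
Let $A$ be stable, and let $C_j$ be large near $K_j$ for $j=1,2$. Assume
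that either
\begin{itemize}
\item[(a)] condition \emph{(iii)} of Theorem \ref{thm:criterion} holds,
or
\item[(b)] $\Prim A$ is Hausdorff, and $K_1\subseteq\supp g$ for some
$g$ such that $(g,g)$ has the diagonalization property.
\end{itemize}
Then, for $x\in A$ and $\tau>0$, there are hereditary \cst-subalgebras
$C_j'\subseteq C_j$, large near $K_j$, with
\begin{equation}\label{eq:sep}
\|c_1xc_2\|\le\tau\|c_1\|\,\|c_2\|\qquad(c_j\in C_j').
\end{equation}
\end{lem}

\begin{proof}
We may assume $\|x\|\le1$. Let $C_j$ be $V_j$-large with
$K_j\subseteq V_j$.

(a): Take $g_1,g_2$ as in (iii) and write $g_j=z_j^*z_j$ with
$z_jz_j^*\in C_j$. Choose $\delta$ such that
$G_j:=\her((g_j-\delta)_+)$ is large near $K_j$. The matrix with
diagonal $(g_1,g_2)$ and upper right entry $z_1^*xz_2$ is positive. By
diagonalization and Remark \ref{rems:basic}(ii) there are $s_j$ with
\[
s_j^*g_js_j=(g_j-\delta/2)_+\,,\qquad
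\|s_1^*z_1^*xz_2s_2\|\le\tau\delta/2 .
\]
Let $h(t):=\max(t-\delta/2,\,\delta/2)^{-1/2}$ and
$w_j:=z_js_jh(g_j)$. Then $w_j$ is a contraction, $w_j^*w_j$ acts as a
unit on $G_j$, and $\|w_1^*xw_2\|\le\tau$. So $C_j':=w_jG_jw_j^*$ is a
hereditary subalgebra of $C_j$, and \eqref{eq:sep} holds. It is large
near $K_j$ because $(w_jz)^*(w_jz)=z^*z$ whenever $zz^*\in G_j$.

(b): Bounded continuous functions on $\Prim A$ are central multipliers.
Choose open sets $U_j\supseteq K_j$ with compact closures
$L_j\subseteq V_j$ and $L_1\subseteq\supp g$, and put $L:=L_1\cap L_2$.
A finite direct sum gives a properly infinite $a\in A_+$ with
$L_j\subseteq\supp a\subseteq V_j$, and $C_j$ contains a copy of
$a\oplus a$. By Lemma \ref{lem:large}, $C_j$ has orthogonal hereditary
subalgebras $D_j,E_j$ that are $W_j$-large for an open
$W_j\supseteq L_j$.

Choose an open $N\supseteq L$ with compact closure in
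$W_1\cap W_2\cap\supp g$, and $\chi\in C_c(W_1\cap W_2)$ with
$0\le\chi\le1$ and $\chi|N=1$. Write $\chi^2g=z_j^*z_j$ with
$z_jz_j^*\in D_j$. The matrix with diagonal $(g,g)$ and entry
$z_1^*xz_2$ is positive. For small $\delta$ the algebra
$G:=\her((g-\delta)_+)\cap A(N)$ is $N$-large. Define $w_j$ as in (a).
Since $\chi|N=1$, the element $w_j^*w_j$ still acts as a unit on $G$. So
the algebras $D_j':=w_jGw_j^*\subseteq D_j$ are $N$-large and satisfy
\eqref{eq:sep}.

Let $E_j':=E_j\cap A(\Prim A\setminus L)$, and let $C_j'$ be the
intersection of $A(U_j)$ with the hereditary subalgebra generated by
$D_j'+E_j'$. Take $\omega\in C_c(N)$ with $0\le\omega\le1$ and
$\omega|L=1$. For $b\in A(U_j)_+$ write $\omega b=y^*y$ and
$(1-\omega)b=z^*z$ with $yy^*\in D_j'$ and $zz^*\in E_j'$. Then
$b=(y+z)^*(y+z)$, so $C_j'$ is $U_j$-large. We check \eqref{eq:sep}
modulo each primitive ideal $\fp$. For $\fp\notin L$ the product
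vanishes. For $\fp\in L$ the image of $C_j'$ lies in the image of $D_j'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If (i) holds, then the family $A_+\ot e_{11}$ gives (ii) and (iv).

(ii)$\Rightarrow$(iii): Let $g_j$ be the direct sum of finitely many
members of $\cG$ whose supports lie in $V_j$ and cover $K_j$. It is
properly infinite. A positive matrix with diagonal $(g_1,g_2)$ is also a
larger matrix with diagonal entries in $\cG$, and we diagonalize it as
such.

Now assume (iii), or assume (iv) with Hausdorff spectrum. Local pure
infiniteness passes to $A\ot\cK$, because $A_+\ot e_{11}$ is a filling
family for $A\ot\cK$. Strong pure infiniteness passes to hereditary
subalgebras \cite[prop.~5.11]{KR2}. So we may assume that $A$ is stable.
Let $\cF$ be the set of properly infinite elements of $A_+$. In case
(iv) keep only those that lie in $A(\supp g)$ for some $g$ as in (iv).
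The family $\cF$ is filling, since primitive ideals are prime. By
\cite[thm.~1.1]{KS} it suffices to show that $\cF$ has the
diagonalization property.

Let $[a_{ij}]\in M_n(A)_+$ have diagonal entries $a_j\in\cF$, and let
$\eps,\tau>0$. Choose $\delta$ such that $C_j:=\her((a_j-\delta)_+)$ is
large near $K_\eps(a_j)$ for all $j$. Put $h(t):=\max(t,\delta)^{-1/2}$.
Apply Lemma \ref{lem:separate} to each pair $i<j$ in turn, with
$x:=h(a_i)a_{ij}h(a_j)$. Later steps only shrink the subalgebras, so
they preserve the earlier inequalities \eqref{eq:sep}. Finally write
$(a_j-\eps)_+=z_j^*z_j$ with $z_jz_j^*$ in the last version of $C_j$,
and put $s_j:=h(a_j)z_j$. Then
\[
s_j^*a_js_j=(a_j-\eps)_+\,,\qquad
\|s_i^*a_{ij}s_j\|\le\tau\,\|a_i\|^{1/2}\|a_j\|^{1/2}\quad(i\ne j).
\qedhere
\]
\end{proof}

\section{An obstruction on the state space}\label{sec:euler}

For a state $\varphi$ let $(\pi_\varphi,H_\varphi,\xi_\varphi)$ be its
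GNS triple. For $B=M_n$ the next lemma follows from the fact that every
vector field on $\C P^{n-1}$ has a zero. In general the class $[1]$
takes the place of the Euler characteristic.

\begin{lem}\label{lem:eigen}
Let $B$ be a unital \cst-algebra with $[1]\ne0$ in $K_0(B)$, let $X$ be
its state space with the weak* topology, and let $b\in C(X,B)$. Then
$\pi_\varphi(b(\varphi))\xi_\varphi\in\C\xi_\varphi$ for some
$\varphi\in X$.
\end{lem}

\begin{proof}
The distance from $\pi_\varphi(c)\xi_\varphi$ to $\C\xi_\varphi$ is
$d_\varphi(c):=(\varphi(c^*c)-|\varphi(c)|^2)^{1/2}$. It is continuous
in $\varphi$ and $1$-Lipschitz in $c$. If the lemma fails, there is
$\delta>0$ with $d_\varphi(b(\varphi))\ge3\delta$ for all $\varphi$.

By the Stone--Weierstrass theorem there are a continuous affine map
$L\colon X\to\R^m$ and a compactly supported continuous map
$\beta\colon\R^m\to B$ with $\|\beta(L\varphi)-b(\varphi)\|\le\delta$.
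By uniform continuity there is $\eta>0$ such that
\begin{equation}\label{eq:var}
d_\varphi(\beta(y))\ge\delta\quad\text{whenever}\quad
|y-L\varphi|\le\eta .
\end{equation}
For $(y,\lambda)\in\R^m\times\C$ put
$a(y,\lambda):=(\beta(y)-\lambda)^*(\beta(y)-\lambda)$. The inequality
\[
\psi(a(y,\lambda))<\min\spec a(y,\lambda)+\delta^2
\]
is convex in $\psi\in X$, and it has a constant solution near each
point. A smooth partition of unity gives solutions $\psi_{y,\lambda}$
for which
\[
G(y,\lambda):=y-L\psi_{y,\lambda}
\]
is smooth. If $|G(y,\lambda)|\le\eta$, then
$\psi_{y,\lambda}(a(y,\lambda))\ge\delta^2$ by \eqref{eq:var}. In that
case $a(y,\lambda)$ is invertible, so $\beta(y)-\lambda$ is left
invertible.

Fix $r>\sup\|\beta\|$, and let $\Delta\subseteq\C$ be the closed disc of
radius $r$ around $0$. By Sard's theorem some $v$ with $|v|<\eta$ is a
regular value of $G$ and of $G|\R^m\times\partial\Delta$. Then
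\[
M:=G^{-1}(v)\cap(\R^m\times\Delta)
\]
is an oriented surface with boundary
$\partial M=M\cap(\R^m\times\partial\Delta)$. It is compact because
$L(X)$ is bounded. For the same reason the self-map
$(y,\lambda)\mapsto(G(y,\lambda),\lambda)$ of
$\R^m\times\partial\Delta$ is properly homotopic to the identity. Hence
the projection $\partial M\to\partial\Delta$ has degree $\pm1$.

The invertible elements are open and closed among the left invertible
ones, since they are those $c$ for which the projection
$c(c^*c)^{-1}c^*$ equals $1$. So $\beta(y)-\lambda$ is invertible on
every component of $M$ that meets $\partial M$. Its restriction to
$\partial M$ is therefore null-homologous in $\mathrm{GL}(B)$. On
$\partial M$ it is homotopic to $-\lambda1$ through the invertible
elements $t\beta(y)-\lambda$. It follows that the loop
$\lambda\mapsto\lambda1$ is zero in $H_1(\mathrm{GL}(B);\Z)$. But the
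homomorphism $H_1(\mathrm{GL}(B);\Z)\to K_1(SB)\cong K_0(B)$ sends this
loop to $[1]$, by Bott periodicity. This is a contradiction.
\end{proof}

Let $\cT$ be the Cuntz--Toeplitz algebra, generated by two isometries
$t_1,t_2$ with orthogonal ranges. It contains $\cK$ as an ideal with
quotient $\cO_2$, and $[1]$ generates $K_0(\cT)\cong\Z$ \cite{Cuntz}.
In this section and the next, $X$ is the state space of $\cT$ and
\[
Q:=C(X,\cO_2).
\]
By Keller's theorem on infinite-dimensional metrizable compact convex
sets, $X$ is homeomorphic to the Hilbert cube.

\begin{prop}\label{prop:D}
There are a unital separable nuclear continuous field $D$ over $X$ and a
$C(X)$-linear *-epimorphism $\sigma\colon D\to Q$ such that
\begin{itemize}
\item[(i)] the unit of $D$ is not properly infinite;
\item[(ii)] if $\varphi\in X$, $a\in(D_\varphi)_+$ and
$\sigma_\varphi(a)\ne0$, then $1\precsim a$ in $D_\varphi$.
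\end{itemize}
\end{prop}

\begin{proof}
Let $H$ be the Hilbert $C(X)$-module obtained from $C(X,\cT)$ and the
form $\langle b,c\rangle(\varphi):=\varphi(b(\varphi)^*c(\varphi))$. Its
fibres are the spaces $H_\varphi$. Let $\xi\in H$ be the class of $1$,
let $p\in\cK(H)$ be the projection onto $\xi C(X)$, and let
$\pi\colon C(X,\cT)\to\cL(H)$ be left multiplication. Put
\[
E:=\{(\pi(b)+k,\,b)\,;\ b\in C(X,\cT),\ k\in\cK(H)\}
\subseteq\cL(H)\oplus C(X,\cT).
\]
This is a split extension of $C(X,\cT)$ by $\cK(H)$, so it is separable
and nuclear. Its fibres are
\[
E_\varphi=\{(\pi_\varphi(b)+k,\,b)\,;\ b\in\cT,\ k\in\cK(H_\varphi)\}.
\]
For $S\in\cL(H)$ the function
$\varphi\mapsto\|S_\varphi\|=\sup_{\|\zeta\|\le1}\|(S\zeta)(\varphi)\|$
is lower semicontinuous. Hence $E$ is a continuous field. Let
$q:=(1-p,1)$ and $D:=qEq$. Let $\sigma$ be the second coordinate followed
by $\cT\to\cO_2$.

(i): If $q$ were properly infinite, there would be
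$S_1,S_2\in(1-p)\cL(H)(1-p)$ with $S_i^*S_j=\delta_{ij}(1-p)$. Then
$\zeta:=S_1\pi(t_1)\xi+S_2\pi(t_2)\xi$ is orthogonal to $\xi$, and
Bessel's inequality gives
\[
\langle\zeta,\zeta\rangle(\varphi)
=2-|\varphi(t_1)|^2-|\varphi(t_2)|^2\ge1 .
\]
Any $b\in C(X,\cT)$ with $\|\pi(b)\xi-\zeta\|<1$ contradicts
Lemma \ref{lem:eigen}.

(ii): Regard $\cT$ as a subalgebra of $E_\varphi$. Since $\cO_2$ is
simple and purely infinite, there is $b\in\cT$ with $b^*ab=1+k_1+k_2$,
where $k_1\in\cK(H_\varphi)$ and $k_2\in\cK\subseteq\cT$. The isometries
$w_n:=t_2^nt_1$ have orthogonal ranges, so $w_n^*k_jw_n\to0$ for
$j=1,2$. Thus $q\le1\precsim a$ in $E_\varphi$, and $q\precsim a$ also
holds in the corner $D_\varphi$.
\end{proof}

\section{Continuous fields of Kirchberg algebras}\label{sec:field}

The fibres of $D$ fail to be purely infinite because of $\ker\sigma$. We
replace $D$ by an algebra $R$ with approximate endomorphisms that move
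every element out of this kernel, and then we pass to a limit.

The mapping cylinder
\[
Z:=\{(d,f)\in D\oplus C([0,1],Q)\,;\ f(0)=\sigma(d)\}
\]
is a unital separable nuclear continuous field over $X$.
Theorem \ref{thm:Bla} gives a unital $C(X)$-linear embedding
$\kappa\colon Z\to Q$. Define an embedding $\iota\colon D\to Q$ by
$\iota(d):=\kappa(d,\sigma(d))$, where $\sigma(d)$ is read as a constant
path. Put
\[
R:=\{(d,f)\in Z\,;\ f(1)=\iota(d)\}.
\]
This is a unital continuous field, and it is an extension of $D$ by
$C_0((0,1),Q)$. So $R$ is separable and nuclear, and its unit is not
properly infinite. We call $f$ the \emph{path} of $(d,f)$.

The formulas
\[
\gamma_t(d,f):=f(t),\qquad
\gamma_{1+t}(d,f):=\kappa\bigl(d,\ s\mapsto f(ts)\bigr)
\qquad(0\le t\le1)
\]
define a homotopy of unital $C(X)$-linear *-homomorphisms
$\gamma_t\colon R\to Q$, $t\in[0,2]$. It ends at the embedding
$\gamma_2=\kappa|R$. It starts at $\gamma_0=\sigma\circ\rho_0$, where
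$\rho_0(d,f):=d$. We lift it approximately with a quasi-central
approximate unit. This technique goes back to \cite{CH,Voi}; see
\cite{Shu} for general homotopy lifting theorems.

\begin{lem}\label{lem:lift}
There are $C(X)$-linear u.c.p.\ maps $\alpha_n\colon R\to D$ with
$\sigma\circ\alpha_n=\kappa|R$ and
$\|\alpha_n(ab)-\alpha_n(a)\alpha_n(b)\|\to0$ for all $a,b\in R$.
\end{lem}

\begin{proof}
Let $F\subseteq R$ be a finite set of contractions and $\eps>0$. By the
Choi--Effros theorem the inclusion $\cO_2\subseteq Q$ has a u.c.p.\ lift
$\ell_0\colon\cO_2\to D$. Then $\ell(\chi\ot b):=\chi\ell_0(b)$ defines a
$C(X)$-linear u.c.p.\ section of $\sigma$. Choose $0=t_0<\dots<t_N=2$
with $\|\gamma_{t_i}(b)-\gamma_{t_{i+1}}(b)\|\le\eps$ for $b\in F$. Put
$\rho_i:=\ell\circ\gamma_{t_i}$ for $i\ge1$. So
$\sigma\circ\rho_i=\gamma_{t_i}$ for all $i\geq0$.

Let $h_0,\dots,h_N$ be the piecewise linear partition of unity on
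$[0,1]$ with $h_i(j/N)=\delta_{ij}$. Let $e$ run through an approximate
unit of $\ker\sigma$ that is quasi-central in $D$, and put
\[
y_i:=h_i(1-e)^{1/2},\qquad
\alpha(a):=\sum_{i=0}^Ny_i\,\rho_i(a)\,y_i .
\]
The map $\alpha$ is $C(X)$-linear and u.c.p. We have
$\sigma\circ\alpha=\kappa|R$, because $\sigma(y_i)=\delta_{iN}$. For
$a,b\in F$, up to terms that tend to zero along the approximate unit,
\[
\alpha(a)\alpha(b)-\alpha(ab)
=\sum_{|i-j|\le1}y_iy_j\,c_{ij}\,y_jy_i,\qquad
c_{ij}:=\rho_i(a)\rho_j(b)-\rho_i(ab).
\]
Here $c_{00}=0$ and $\|\sigma(c_{ij})\|\le\eps$. For $i\ge1$ we have
$h_i(0)=0$, so $y_ik\to0$ for all $k\in\ker\sigma$. We may therefore
replace each $c_{ij}$ by an element of norm at most $\eps$. Since
$\sum_{i,j}y_i^2y_j^2=1$, the sum then has norm at most $\eps$. So
$\alpha$ is multiplicative on $F$ within $2\eps$ for a suitable $e$.
As $R$ is separable, the lemma follows.
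\end{proof}

\begin{prop}\label{prop:endo}
For every finite set $F\subseteq R$ and every $\eps>0$ there is a
$C(X)$-linear u.c.p.\ complete isometry $\theta\colon R\to R$ such that
\begin{itemize}
\item[(i)] $\|\theta(ab)-\theta(a)\theta(b)\|\le\eps$ for $a,b\in F$;
\item[(ii)] for all $a\in R_+$, $x\in X$ and $t\in[0,1]$, the path $f_a$
of $\theta(a)$ satisfies $\|f_a(t)(x)\|\ge\|a_x\|/2$.
\end{itemize}
\end{prop}

\begin{proof}
We apply Theorem \ref{thm:Gabe} to the unital *-homomorphisms $\kappa|R$
and $(\iota\circ\alpha_n)_n$ from $R$ to $Q_\infty$. Every separable
subalgebra of $Q_\infty$ commutes with a unital copy of $\cO_2$, since
$\cO_2\cong\cO_2^{\ot\infty}$.

Let $a\in R_+$ and $\nu(x):=\|a_x\|$, so that $\nu\in C(X)$. From
$\sigma\circ\alpha_n=\kappa|R$ we get
\begin{equation}\label{eq:norms}
\|\iota\alpha_n(a)(x)\|=\|\alpha_n(a)_x\|=\|\kappa(a)(x)\|=\nu(x).
\end{equation}
We claim that any sequence $b_n\in Q_+$ with $\|b_n(x)\|=\nu(x)$
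generates the same ideal of $Q_\infty$ as $\nu$. One inclusion follows
from $b_n\le\nu$. For the other let $\eta>0$. The elements
$(b_n-\eta)_+$ and $(\nu-\eta)_+$ have the same support, and $Q$ is
purely infinite. So $(\nu-2\eta)_+=z_n^*z_n$ with
$z_nz_n^*\in\her((b_n-\eta)_+)$. The sequence $(z_n)$ is bounded, and
$z_n^*b_nz_n\ge\eta(\nu-2\eta)_+$. This proves the claim.

We may assume that $F$ consists of contractions and contains $1$. By
Theorem \ref{thm:Gabe} there are $\alpha=\alpha_n$ and a unitary
$u\in Q$ such that, for $a,b\in F$,
\[
\|\alpha(ab)-\alpha(a)\alpha(b)\|\le\eps,\qquad
\|u\kappa(ab)u^*-\iota\alpha(ab)\|\le\eps/3 .
\]
The unitary group of $Q$ is connected, because $K_1(Q)=0$ and
$Q\cong Q\ot\cO_\infty$ \cite[lem.~2.1.7]{Phi}. Let $(u_t)_{t\in[0,1]}$
be a path of unitaries from $1$ to $u$, and put
\[
f_a(t):=\begin{cases}
u_{2t}\,\kappa(a)\,u_{2t}^*,&0\le t\le1/2,\\
(2-2t)\,u\kappa(a)u^*+(2t-1)\,\iota\alpha(a),&1/2\le t\le1.
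\end{cases}
\]
Then $f_a(0)=\sigma\alpha(a)$ and $f_a(1)=\iota\alpha(a)$. So
$\theta(a):=(\alpha(a),f_a)$ defines a $C(X)$-linear u.c.p.\ map
$R\to R$, and it satisfies (i). It is completely isometric because
$a\mapsto f_a(0)=\kappa(a)$ is. Finally, $f_a(t)(x)$ is a convex
combination of two positive elements of norm $\nu(x)$, by
\eqref{eq:norms}. This gives (ii).
\end{proof}

\begin{lem}\label{lem:two}
Let $x\in X$, and let $c_j=(d_j,f_j)\in(R_x)_+$ satisfy $f_j(t)\ne0$ for
all $t\in[0,1]$ and $j=1,2$. Then $1\precsim c_1\oplus c_2$ in $R_x$.
\end{lem}

\begin{proof}
The fibre $R_x$ is an extension of $D_x$ by $I:=C_0((0,1),\cO_2)$. Since
$\sigma_x(d_1)=f_1(0)\ne0$, Proposition \ref{prop:D}(ii) gives
$r\in R_x$ with $k:=1-r^*c_1r\in I$. The function
$t\mapsto t(1-t)f_2(t)$ is a full element of the purely infinite algebra
$I$, and it lies below $c_2$. Hence $|k|\precsim c_2$, and
$1\le r^*c_1r+|k|\precsim c_1\oplus c_2$.
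\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
We form a generalized inductive limit in the sense of \cite{BlaK}. Fix a
sequence $(z_j)$ that is dense in the unit ball of $R$ and contains a
dense set of positive contractions. We choose finite selfadjoint sets
$F_k\ni1$ of contractions in $R$ and maps $\theta_k$ as in
Proposition \ref{prop:endo}, in the order $F_1,\theta_1,F_2,\dots$.
Write $\theta_{m,k}:=\theta_{m-1}\circ\dots\circ\theta_k$ and
$\theta_{k,k}:=\id$. We require:
\begin{itemize}
\item[(1)] $\|\theta_k(abc)-\theta_k(a)\theta_k(b)\theta_k(c)\|\le2^{-k}$
for $a,b,c\in F_k$;
\item[(2)] $F_{k+1}$ contains $\theta_k(F_k)$ and all
$\theta_{k+1,i}(z_j)$ with $i,j\le k+1$;
\item[(3)] if $a_1,a_2\in F_k$ are positive and $\|(a_j)_x\|\ge3/4$ for
$j=1,2$, then there are $r_1,r_2\in F_{k+1}$ with
$\bigl(\sum_jr_j^*\theta_k(a_j)r_j\bigr)_x\ge1/5$.
\end{itemize}
Only (3) needs an argument. By Proposition \ref{prop:endo}(ii),
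Lemma \ref{lem:two} applies to $c_j:=(\theta_k(a_j)_x-1/4)_+$. So there
are $r_j\in R_x$ with $\sum_jr_j^*r_j=1$ and $r_jr_j^*\in\her(c_j)$.
They satisfy $\sum_jr_j^*\theta_k(a_j)_xr_j\ge1/4$. Contractive lifts of
the $r_j$ satisfy the inequality in (3) on a neighbourhood of $x$. By
compactness, finitely many elements serve for all $a_1,a_2$ and $x$.

Define $\mu_k\colon R\to R_\infty$ by
$\mu_k(a):=(\theta_{m,k}(a))_{m\ge k}$. These maps are $C(X)$-linear
u.c.p.\ complete isometries, and $\mu_{k+1}\circ\theta_k=\mu_k$. Let $A$
be the closure of $\bigcup_k\mu_k(R)$. By (2), the sets $\mu_k(F_k)$
increase, and their union is dense in the unit ball of $A$. By (1) and
(2),
\begin{equation}\label{eq:mult}
\|\mu_k(abc)-\mu_k(a)\mu_k(b)\mu_k(c)\|\le2^{1-k}
\qquad(a,b,c\in F_k).
\end{equation}
So $A$ is a separable unital \cst-subalgebra of $R_\infty$ with $C(X)$
in its centre. By \eqref{eq:mult}, every positive contraction in $A$ is
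a limit of elements $\mu_k(c^*c)$ with $c\in F_k$. By (2) it is then a
limit of elements $\mu_k(a)$ with $a\in F_k$ positive.

\emph{The unit.} If $1\oplus1\precsim1$ held in $R_\infty$, it would
hold in $R$. So the unit of $A$ is not properly infinite.

\emph{Nuclearity.} For any \cst-algebra $C$ and any $y$ in the algebraic
tensor product of $R$ and $C$,
\[
\|(\mu_k\ot\id)(y)\|_{A\ot_{\max}C}\le\|y\|_{\max}=\|y\|_{\min}
=\|(\mu_k\ot\id)(y)\|_{A\ot_{\min}C}.
\]
Such elements are dense in $A\ot_{\max}C$, so $A$ is nuclear.

\emph{The fibres.} By \eqref{eq:fibre} we have
$\|\mu_k(a)_x\|=\|a_x\|$. So $A$ is a continuous field with
infinite-dimensional fibres. Let $b_1,b_2\in(A_x)_+$ have norm one.
Choose $k\ge6$ and positive $a_j\in F_k$ with
$\|\mu_k(a_j)_x-b_j\|\le1/20$. Take $r_j$ from (3) and put
$s_j:=\mu_{k+1}(r_j)_x$. By \eqref{eq:mult},
\[
s_1^*b_1s_1+s_2^*b_2s_2\ \ge\ \tfrac15-\tfrac1{10}-2^{1-k}\ >\ 0 .
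\]
Thus $1\precsim b_1\oplus b_2$. The case $b_1=b_2$ shows that $A_x$ is
simple. As $A_x$ is also unital and infinite-dimensional, each non-zero
hereditary subalgebra contains two orthogonal non-zero positive
elements. Hence $1\precsim b$ for all non-zero $b\in(A_x)_+$, and $A_x$
is purely infinite. In particular $\Prim A=X$.

\emph{Local pure infiniteness.} Let $a\in A_+$ with $a_x\ne0$. There is
a row $r\in M_{1,2}(A)$ such that $r^*ar\ge1/2$ in all fibres over a
neighbourhood $U$ of $x$. Take $\chi\in C_c(U)_+$ with $\chi(x)=1$. Then
\[
\chi a\oplus\chi a\precsim\chi\oplus\chi\precsim r^*\chi ar
\precsim\chi a .
\]
So $\chi a\in\her(a)$ is properly infinite and non-zero at $x$.

Finally, $A$ is nuclear and not purely infinite. So it is not weakly
purely infinite, by \cite[thm.~1.2]{OAI} or by Section \ref{sec:glimm},
and it does not absorb $\cO_\infty$.
\end{proof}

\begin{rem}\label{rem:nonHausdorff}
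Let $A$ be this algebra. Represent $\cO_\infty=C^*(s_1,s_2,\dots)$
unitally on $\ell_2$ and put $B:=A\ot\cK+1\ot\cO_\infty$. We have
$(1\ot s_n)^*k\to0$ for $k\in A\ot\cK$. It follows from the
corresponding properties of $\cO_\infty$ that the pair $(1,1)$ has the
diagonalization property in $B$, and that $1\precsim b$ for all
$b\in B_+\setminus A\ot\cK$. So $B$ is locally purely infinite and
satisfies condition (iv) of Theorem \ref{thm:criterion}. But its ideal
$A\ot\cK$ is not purely infinite, so neither is $B$.
\end{rem}

\section{Weak pure infiniteness and the Global Glimm property}
\label{sec:glimm}

The idea of the next lemma comes from \cite{OAI}: a fixed element of an
exact algebra cannot cancel every matrix contraction.

\begin{lem}\label{lem:perturb}
Let $A$ be locally purely infinite, and suppose that $C^*(F_2)$ is not a
quotient of a \cst-subalgebra of $A$. Let $a,b\in A_+$ and $x\in A$, and
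let $K\subseteq\supp a\cap\supp b$ be compact. Then there are
arbitrarily small $z\in\overline{bAa}$ with $K\subseteq\supp(x+z)$.
\end{lem}

\begin{proof}
Let $\fp\in K$. As $\fp$ is prime, $bAa\not\subseteq\fp$. Functional
calculus gives a contraction $w\in\overline{bAa}$ such that $w^*w$ acts
as a unit on a hereditary subalgebra that is not contained in $\fp$. By
Lemma \ref{lem:copies} there is a *-homomorphism $\psi$ from
$C_0(0,1]\ot\cK$ into this subalgebra whose image is not contained in
$\fp$. After a reparametrization of $(0,1]$, the compact set
$L:=K_1(\psi(\id\ot e_{11}))$ is a neighbourhood of $\fp$. Finitely many
such sets cover $K$. By Remark \ref{rems:basic}(i) we can treat them one
after the other, so it suffices to find a small $z$ with
$L\subseteq\supp(x+z)$.

Let $\eps>0$. Suppose that, for every contraction $m\in M_n\subseteq\cK$
and every $n$, the element $x+\eps w\psi(\id\ot m)$ lies in some
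$\fp_m\in L$. Then $y:=-\eps^{-1}w^*x$ equals $\psi(\id\ot m)$ modulo
$\fp_m$. Evaluation at $1$ factors through the image of $\psi$ in
$A/\fp_m$. So $C^*(y)$ has a representation that sends $y$ to $m$.

The algebra $C^*(F_2)$ has a separating sequence of finite-dimensional
representations \cite[sec.~7.4]{BO}. In the $n$-th one write the
generators as $\exp(8\pi i\,h_{j,n})$ with $1/4\le h_{j,n}\le1/2$, and
take $m_n:=h_{1,n}+ih_{2,n}$. The direct sum of the corresponding
representations maps $C^*(y)$ onto the algebra generated by the two
invertible elements $(h_{j,n})_n$. This algebra contains $C^*(F_2)$,
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glimm}]
Let $A$ be locally purely infinite. The hypotheses pass to hereditary
subalgebras. So it suffices to find, for a compact set
$K\subseteq\Prim A$, an element $z$ with $z^2=0$ and $K\subseteq\supp z$.

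We first find selfadjoint $h,k$ with $K\subseteq\supp[h,k]$. By
Lemma \ref{lem:copies}, $K$ is covered by finitely many compact sets $L$
for each of which there are orthogonal positive contractions
$e_1,e_2,e_3$ and positive $f_j$ with $e_jf_j=f_j$ and
$L\subseteq\supp f_j$. It is enough to show that any selfadjoint pair
$(h,k)$ has a small perturbation whose commutator is non-zero throughout
$L$.

Lemma \ref{lem:perturb} gives a small $z\in\overline{f_1Af_2}$ such that
$y:=e_1he_2+z$ has $L\subseteq\supp y$. Put $h':=h+z+z^*$, so that
$e_1h'e_2=y$. Choose $\eta>0$ such that $b:=(yy^*-\eta)_+$ has
$L\subseteq\supp b$. The lemma also gives an arbitrarily small
$z'\in\overline{bAf_3}$ with $L\subseteq\supp(e_1[h',k]e_3+z')$. Let
$g(t):=\max(t,\eta)^{-1}$, $v:=e_2y^*g(yy^*)z'$ and $k':=k+v+v^*$. Then
$ve_3=v$ and $e_1v=e_1v^*=v^*e_3=0$. Hence
\[
e_1[h',k']e_3=e_1[h',k]e_3+e_1h'v=e_1[h',k]e_3+z',
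\]
as required.

As in \cite{OAI2}, we now pass to the double commutator
$d:=[h,[h,k]]$. The second derivative of the bounded function
$t\mapsto e^{ith}ke^{-ith}$ is $-e^{ith}de^{-ith}$. If $d$ is
semidefinite in some representation, then this function is convex or
concave there, hence constant, and $[h,k]$ vanishes in that
representation. So $K\subseteq\supp d_+\cap\supp d_-$.
Lemma \ref{lem:perturb} with $x=0$ gives $z\in\overline{d_+Ad_-}$ with
$K\subseteq\supp z$, and $z^2=0$.

A weakly purely infinite algebra is locally purely infinite \cite{BK}.
If it has the Global Glimm property, then it is purely infinite
\cite[prop.~4.15]{KR2}, and hence strongly purely infinite
\cite[thm.~1.1]{OAI}.
\end{proof}

The Global Glimm Problem asks whether the Global Glimm property holds
for every \emph{nowhere scattered} algebra, that is, whenever no
quotient has a non-zero elementary ideal. The following variant of the
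infinite tensor products in \cite{HRW} shows that it does not. So the
first assertion of Theorem \ref{thm:glimm} does not extend to nowhere
scattered algebras.

\begin{ex}
There is a unital separable nuclear continuous field with fibres
$M_{2^\infty}$ that has no full square-zero element.
\end{ex}

\begin{proof}
Let $(\Z/2)^2$ act on $M_2$ by conjugation with two anticommuting Pauli
matrices, and on $S^{4^k}\times S^{4^k}$ by the two antipodal maps. The
equivariant $M_2$-valued functions form the section algebra $C_k$ of an
$M_2$-bundle over $Y_k:=\R P^{4^k}\times\R P^{4^k}$. The algebra
$C:=\bigotimes_kC_k$ is a continuous field over $\prod_kY_k$ with fibres
$M_{2^\infty}$.

Let $x_k,y_k$ be the standard generators of $H^1(Y_k;\Z/2)$, and let
$V_n$ be the span of $x_1,y_1,\dots,x_n,y_n$. The selfadjoint elements
of trace zero in the fibres of $C_1\ot\dots\ot C_n$ form a real vector
bundle. Tensor products of Pauli matrices split it into line bundles,
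whose first Stiefel--Whitney classes are the non-zero elements of $V_n$.
Its top Stiefel--Whitney class $w_n$ therefore satisfies $w_0=1$ and
\[
w_n=w_{n-1}\prod_{v\in V_{n-1}}(v+x_n)(v+y_n)(v+x_n+y_n).
\]
The component of highest degree in $x_n,y_n$ is
$w_{n-1}\cdot(x_n^2y_n+x_ny_n^2)^{4^{n-1}}$. By induction and the
K\"unneth formula it is non-zero. So every selfadjoint element of
$C_1\ot\dots\ot C_n$ is scalar in some fibre.

Suppose that $z\in C$ is full and $z^2=0$. Then $\|z_y\|\ge\delta>0$ for
all $y$, and the spectrum of $(z+z^*)_y$ contains $\pm\|z_y\|$. A
selfadjoint element of some $C_1\ot\dots\ot C_n$ at distance less than
$\delta$ from $z+z^*$ is then nowhere scalar. This is a contradiction.
\end{proof}

\end{document}
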